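\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}
\newcommand{\cH}{\mathcal H}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ind}{ind}

\title[Intrinsic volumes]{Intrinsic volumes of\\collapsing Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the limit of the total scalar curvature of $n$-manifolds collapsing with a lower sectional curvature bound.
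It is $4\pi$ times the sum of the volumes of the $(n-2)$-dimensional strata of the limit space, weighted by the Euler characteristics of the fibers.
More generally, we bound the intrinsic volume $V_i$ uniformly, and we compute its limit if the fibers over the strata of dimension $>i$ have zero Euler characteristic, or if the limit space is smooth.
This is done for $i\ge n-4$ under a lower bound on sectional curvature, and for all $i$ under a lower bound on the curvature operator.
These results belong to a conjecture of Alesker, whose case $i=0$ was proved by Fujioka.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is concerned with the problem below.
The dimension $n$ is fixed, and the lower curvature bound is normalized to be $-1$.

\begin{prob}\label{prob:main}
Let $M_j$ be closed connected Riemannian $n$-manifolds with sectional curvature $\ge-1$ that converge to a compact Alexandrov space $X$ in the Gromov-Hausdorff sense.
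Express the limits of the intrinsic volumes of $M_j$ in terms of data on $X$.
\end{prob}

The intrinsic volumes $V_0(M),\dots,V_n(M)$ are the normalized coefficients of Weyl's tube formula.
Each $V_i(M)$ is the total mass of a signed measure $V_i(M,\cdot)$, whose density is a polynomial of degree $(n-i)/2$ in the curvature, and is zero for odd $n-i$ (see \eqref{eq:V}).
In particular
\[V_n(M)=\operatorname{vol}M,\qquad V_{n-2}(M)=\frac1{4\pi}\int_M\scal,\qquad V_0(M)=\chi(M).\]

If the sequence \textit{collapses}, that is, if $\dim X<n$, the answer must involve the topology that disappears in the limit.
Let $\mathcal E$ be the finite set of primitive extremal subsets of $X$.
Their main parts $\mathring E$ stratify $X$ (Perelman-Petrunin \cite{PP}).
Along a subsequence, the Euler characteristic of a small ball in $M_j$ lying over a point of $\mathring E$ stabilizes to an integer $F(E)$, the Euler characteristic of the fiber over $E$ (see Proposition \ref{prop:F}).
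We always assume that such a subsequence has been chosen.
Alesker, in a joint project with Petrunin, predicted the following.

\begin{conj}[Alesker \cite{A:conj}]\label{conj:A}
In the setting of Problem \ref{prob:main},
\begin{enumerate}
\item $|V_i(M_j)|$ is bounded in terms of $n$ and an upper bound for the diameter;
\item there are numbers $V_i(\mathring E)$, independent of the sequence, such that
\[\lim_{j\to\infty}V_i(M_j)=\sum_{E\in\mathcal E}F(E)\cdot V_i(\mathring E).\]
Here $V_i(\mathring E)$ is zero if $\dim E<i$, is the Hausdorff measure $\cH^i(\mathring E)$ if $\dim E=i$, and is the Euler characteristic with compact support if $i=0$.
\end{enumerate}
\end{conj}

The conjecture does not specify $V_i(\mathring E)$ for $0<i<\dim E$.
The closest earlier results are as follows.
\begin{itemize}
\item The case $i=n$ is the volume convergence theorem of Burago-Gromov-Perelman \cite{BGP}.
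\item For $i=0$, (1) is a consequence of Gromov's Betti number theorem \cite{G}, and (2) is the main theorem of Fujioka \cite{F:euler}.
\item For $i=n-2$, (1) is due to Petrunin \cite{Pet}; see Li \cite{Li} and Jiang-Li \cite{JL} for recent extensions.
Lebedeva-Petrunin \cite{LP} proved convergence when there is no collapse.
\item Ge-Li-Li \cite{GLL} estimated the total scalar curvature under a lower bound on the curvature operator.
Xu \cite{Xu} and Hu \cite{Hu} studied its limit along the blow-downs of a fixed open manifold of nonnegative curvature.
\item Alesker \cite{A:conv} treated a fixed Riemannian submersion with shrinking fibers, and Alesker-Katz-Prosanov \cite{AKP} treated surfaces.
\end{itemize}

We extend Fujioka's formula from the Euler characteristic to higher intrinsic volumes.
Let $\bar R$ be the sum of the curvature tensor of $M$ and the tensor of constant curvature $1$.
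We call $M$ \textit{$q$-admissible} if it has sectional curvature $\ge-1$ and the restriction of $\bar R$ to every tangent subspace of even dimension $\le q$ has nonnegative Pfaffian.
There are two basic cases.
\begin{itemize}
\item If $q\le5$, every manifold with sectional curvature $\ge-1$ is $q$-admissible.
\item A manifold with curvature operator $\ge-1$ is $q$-admissible for all $q$.
\end{itemize}
Thus, for $i\ge n-4$, the admissibility assumption in the following theorems is automatic.
We write $\wto$ for the weak convergence of measures pushed forward by Gromov-Hausdorff approximations.

\begin{thm}\label{thm:main}
Let $M_j$ and $X$ be as in Problem \ref{prob:main}, and let $M_j$ be $(n-i)$-admissible.
Suppose that $F(E)=0$ whenever $\dim E>i$.
Then
\[V_i(M_j,\cdot)\wto\sum_{\dim E=i}F(E)\cdot\cH^i|_{\mathring E}.\]
In particular the formula of Conjecture \ref{conj:A}(2) holds.
If moreover $n-i$ is odd, then $F(E)=0$ also for $\dim E=i$.
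\end{thm}

For $i\ge1$, the assumption on $F$ says exactly that the conjectured formula contains no unspecified term.
It is satisfied if $\dim X\le i+1$ and $n-i$ is even, by the last assertion applied to $i+1$.
This gives the following corollary.

\begin{cor}\label{cor:scal}
For every collapsing sequence as in Problem \ref{prob:main},
\[\lim_{j\to\infty}\int_{M_j}\scal=4\pi\sum_{\dim E=n-2}F(E)\cdot\cH^{n-2}(\mathring E).\]
If $\dim X\le n-3$, this limit is zero, and for $n\ge4$ we have
\[\lim_{j\to\infty}V_{n-4}(M_j)=\sum_{\dim E=n-4}F(E)\cdot\cH^{n-4}(\mathring E).\]
\end{cor}

The first formula confirms the predictions of \cite[Section 4]{A:conj} for the total scalar curvature in all codimensions of collapse.
Together with \cite{F:euler}, it determines the limits of all intrinsic volumes of collapsing manifolds of dimension $\le4$.

When $X$ is smooth, no assumption on $F$ is needed.

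\begin{thm}\label{thm:smooth}
Let $M_j$ and $X$ be as in Problem \ref{prob:main}, and let $M_j$ be $(n-i)$-admissible.
If $X$ is a closed Riemannian manifold, then
\[V_i(M_j,\cdot)\wto F(X)\cdot V_i(X,\cdot).\]
\end{thm}

Both theorems depend on an estimate that yields Conjecture \ref{conj:A}(1) for admissible manifolds, even for the total variation.

\begin{thm}\label{thm:bound}
Let $M$ be a complete $(n-i)$-admissible $n$-manifold.
Then
\[|V_i(M,\cdot)|(B(x,r))\le C(n)\,r^i\]
for all $x\in M$ and $0<r\le1$.
\end{thm}

\begin{rem}
We do not prove Conjecture \ref{conj:A} in full.
For $q\ge6$, admissibility does not follow from the sectional curvature bound, by Geroch's example \cite{Ger}.
If $X$ is singular and $F\neq0$ on some stratum of dimension $>i>0$, we bound $V_i(M_j)$ but do not identify its limit.
Note also that the result of \cite{F:euler} on $V_0$ needs neither admissibility nor smoothness of $M_j$.
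\end{rem}

The proof in \cite{F:euler} is topological, whereas ours is analytic.
From Petrunin \cite{Pet} we take the idea of an induction over level sets of strainer maps.
In place of the Bochner formula and the two-dimensional Gauss-Bonnet formula, we use the Gaussian form of Mathai-Quillen \cite{MQ}.
For a suitable semiconcave function, this form dominates all products of curvatures and Hessians of a given degree, up to terms of lower degree.
The nonnegativity of the terms of the Gauss-Bonnet integrand is classical (\cite{Ch}, \cite{BK}) and is also used in \cite{GLL}.
In this way we bound the curvature integrals on annuli of arbitrary modulus, and a variant of Gromov's critical point argument \cite{G} turns this into a bound on balls.
The same domination shows that no curvature survives in the limit over the set where $F=0$.
This removes the boundary terms from the Gauss-Bonnet formula on the fibers, and Theorem \ref{thm:main} follows.

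\step{Organization}
Section \ref{sec:pre} collects the integral identities and the facts from Alexandrov geometry that we need.
Theorems \ref{thm:bound}, \ref{thm:main}, and \ref{thm:smooth} are proved in Sections \ref{sec:bound}, \ref{sec:main}, and \ref{sec:smooth}, respectively.
Appendix \ref{sec:A} contains the passage from annuli to balls.

\section{Preliminaries}\label{sec:pre}

We use the basic theory of Alexandrov spaces \cite{BGP} and extremal subsets \cite{PP} freely.
The distance function from $x$ is denoted by $d_x$, and $\An(x;s,r)=\{s\le d_x\le r\}$.
Except in Section \ref{sec:smooth}, the constants $C$ and those implicit in $O(\cdot)$ depend only on $n$.

\step{Double forms}
A double form of type $(p,p')$ is a section of $\Lambda^pT^*M\otimes\Lambda^{p'}T^*M$.
Double forms are multiplied by taking the wedge product in each factor, with no additional sign.
A form of type $(p,p)$ is said to have \textit{degree} $p$, and such forms commute with each other.
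The metric $g$, Hessians, and the forms $\xi^2=\xi\otimes\xi$ for $1$-forms $\xi$ have degree $1$.
The curvature tensor $R$ has degree $2$, where $R(e_1,e_2;e_1,e_2)$ is the sectional curvature for orthonormal $e_1,e_2$.
Thus $\bar R=R+g^2/2$.

Put $g_c=g^c/c!$ and $g_{-1}=0$.
In an orthonormal coframe, $g_c$ is the sum of all products of $c$ distinct forms $(e^\alpha)^2$.
If $L$ is a $d$-dimensional submanifold and $\omega$ has degree $d$ part $\omega_d$, then $\int_L\omega$ denotes the integral of $\omega_d(e_1,\dots,e_d;e_1,\dots,e_d)$, where $\{e_\alpha\}$ is an orthonormal basis of $TL$.
With this identification of forms and measures,
\begin{equation}\label{eq:V}
V_i(M,\cdot)=(2\pi)^{-(n-i)/2}\,e^Rg_i.
\end{equation}
The density of a form is unchanged by transposition.
Hence one factor $\xi\otimes\xi'$ in an integrand can be replaced by its symmetric part if all the other factors are symmetric.

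For forms of degree $p$, we write $P\ge0$ if $P(v_1,\dots,v_p;v_1,\dots,v_p)\ge0$ for all vectors $v_\alpha$.
A contraction of a decomposable multivector is decomposable, so $P\ge0$ implies $P\xi^2\ge0$.
Therefore $PA\ge0$ for every symmetric $A\ge0$ of degree $1$.
For symmetric $H$ and $A$ of degree $1$, it follows that
\begin{equation}\label{eq:order}
\pm P'\le P\ \text{ and }\ \pm H\le A\quad\Longrightarrow\quad\pm P'H\le PA,
\end{equation}
because $2(PA\pm P'H)=(P+P')(A\pm H)+(P-P')(A\mp H)$.

A manifold with sectional curvature $\ge-1$ is $q$-admissible if and only if $\bar R^a\ge0$ for $2a\le q$.
For $a=2$ this is Milnor's lemma \cite{Ch}: a four-dimensional algebraic curvature tensor with nonnegative sectional curvature has nonnegative Pfaffian.
If the curvature operator is $\ge-1$, then $\bar R$ is a sum of forms $\omega\otimes\omega$, and so are all its powers (cf.\ \cite{BK}).
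This justifies the two basic cases in Section \ref{sec:intro}.

\step{The Mathai-Quillen form}
Let $L$ be any Riemannian $d$-manifold without boundary.
In this step all quantities are intrinsic to $L$.
For a smooth function $u$, set
\[\Omega(u)=e^{-|\nabla u|^2/2}\exp(R-\nabla^2u).\]
Let $D$ be the covariant exterior derivative in the first factor, and let $\iota_u$ be the contraction with $\nabla u$ in the second factor.
The next two lemmas are versions of the transgression formula of \cite{MQ}.

\begin{lem}\label{lem:mq}
For every compactly supported form $\sigma$ of type $(c,c+1)$,
\[\int_L(D\sigma+\iota_u\sigma)\,\Omega(u)=0.\]
In particular,
\begin{equation}\label{eq:boch}
\int_LD\sigma\,e^R=0,\qquad\int_L\iota_u\sigma\,e^R=\int_LD\sigma\,\nabla^2u\,e^R.
\end{equation}
\end{lem}

\begin{proof}
We have $DR=0$, $D\nabla^2u=-\iota_uR$, and $D(|\nabla u|^2/2)=\iota_u\nabla^2u$.
Hence $D\Omega=\iota_u\Omega$ for $\Omega=\Omega(u)$.
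Stokes' theorem gives
\[0=\int_LD(\sigma\,\Omega_{d-c-1})=\int_L\bigl(D\sigma\,\Omega_{d-c-1}+(-1)^c\sigma\,\iota_u\Omega_{d-c}\bigr).\]
The form $\sigma\,\Omega_{d-c}$ has type $(d,d+1)$ and so vanishes.
Applying $\iota_u$ to it, we get $(-1)^c\sigma\,\iota_u\Omega_{d-c}=\iota_u\sigma\,\Omega_{d-c}$, which proves the first formula.
For \eqref{eq:boch}, replace $u$ by $tu$ and expand to first order in $t$.
\end{proof}

We will only use forms $\sigma=\psi\,(1\otimes dv)\,\Pi g^l$, where $\Pi=dv_1^2\cdots dv_s^2$ and $\psi,v,v_r$ are functions.
If $\Pi_r$ denotes $\Pi$ with the $r$-th factor omitted, then
\begin{equation}\label{eq:sigma}
\begin{aligned}
D\sigma&=\Bigl((d\psi\otimes dv+\psi\nabla^2v)\Pi-\psi\sum_r(dv_r\otimes dv)\nabla^2v_r\,\Pi_r\Bigr)g^l,\\
\iota_u\sigma&=\psi\Bigl(\langle\nabla u,\nabla v\rangle\Pi-\sum_r\langle\nabla u,\nabla v_r\rangle(dv_r\otimes dv)\Pi_r\Bigr)g^l\\
&\qquad-l\psi\,(du\otimes dv)\Pi g^{l-1}.
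\end{aligned}
\end{equation}
Observe that each term has at most one nonsymmetric factor.

\begin{lem}\label{lem:trans}
Let $w,h,\phi$ be smooth functions on $L$, where $\phi$ has compact support.
If $h$ has no critical points on $\supp\phi$, then
\begin{multline*}
\int_L\phi\,\Omega(w)g_c\\
=\int_0^\infty\!\!\int_L\Omega(w-th)\bigl((d\phi\otimes dh)\,g_c+\phi\,((t\,dh-dw)\otimes dh)\,g_{c-1}\bigr)\,dt.
\end{multline*}
For $c=0$ one may allow nondegenerate critical points $z$, provided that the term $(2\pi)^{d/2}\sum_z(-1)^{\ind z}\phi(z)$ is added to the right hand side.
\end{lem}

\begin{proof}
Put $u=w-th$, so that $\partial_t\Omega(u)=(\nabla^2h+\langle\nabla u,\nabla h\rangle)\Omega(u)$.
By Lemma \ref{lem:mq} for $\sigma=\phi(1\otimes dh)g_c$, the inner integral equals $-\partial_t\int_L\phi\,\Omega(u)g_c$.
As $t\to\infty$, the form $\Omega(u)$ tends to zero away from the critical points of $h$.
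If $c=0$, dilate the coordinates around a nondegenerate critical point $z$ by the factor $t$.
Only the term containing $t^d\det\nabla^2h$ survives, and the Gaussian integral gives $(2\pi)^{d/2}(-1)^{\ind z}\phi(z)$.
\end{proof}

\step{Smoothings and frames}
Let $M$ be complete with sectional curvature $\ge-1$.
Applying the convolution of Greene-Wu \cite{GW} to $\cosh d_x$, one obtains for any $\eta>0$ a smooth function $h$ with $|h-d_x|<\eta$ that has the following properties on a prescribed compact subset of $M\setminus\{x\}$.
First,
\[\nabla^2\cosh h\le(\cosh h+\eta)g.\]
Second, $\nabla h(z)$ is $\eta$-close to a convex combination of parallel translates of gradients of $d_x$ at points $\eta$-close to $z$.
We call $h$ a \textit{smoothing} of $d_x$.
The number $\eta$ is always chosen last, depending on $M$, and tends to zero along sequences.
By compactness, $\nabla h$ then inherits, with arbitrarily small error, the convex conditions satisfied by the terminal velocities of all shortest paths from $x$.

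\begin{dfn}
A \textit{$(k,\delta)$-frame} on an open set $U\subset M$ is a smooth map $f=(f_1,\dots,f_k):U\to\mathbb R^k$, together with smooth functions $f_1^-,\dots,f_k^-$, such that
\[|\langle\nabla f_\alpha,\nabla f_\beta\rangle-\delta_{\alpha\beta}|\le\delta,\quad|\nabla(f_\alpha+f_\alpha^-)|\le\delta,\quad\nabla^2f_\alpha\le\delta g,\quad\nabla^2f_\alpha^-\le\delta g.\]
For $k=0$, the only level set of $f$ is $U$.
\end{dfn}

This is a smooth version of a strainer map.
We always assume that $\delta$ is less than a small constant depending only on $n$.
Let $\gamma$ be a unit speed geodesic in $U$ from $x$ to $z$, of length $\ell>0$.
The last three inequalities show that the oscillation of $(f_\alpha\circ\gamma)'$ is at most $(2+\ell)\delta$.
Hence, along $\gamma$,
\begin{equation}\label{eq:lin}
\left|\langle\nabla f_\alpha,\gamma'\rangle-\frac{f_\alpha(z)-f_\alpha(x)}\ell\right|\le(2+\ell)\delta.
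\end{equation}
Setting $L_y=f^{-1}(y)$ and $J=|df_1\wedge\dots\wedge df_k|=1+O(\delta)$, we can write the coarea formula as
\begin{equation}\label{eq:coarea}
\int_{\mathbb R^k}\int_{L_y}\omega\;dy=\int_UJ^{-1}\omega\,df_1^2\cdots df_k^2.
\end{equation}

\step{The limit space}
The function $F$ is provided by the following result of Petrunin, whose proof is given by Fujioka.

\begin{prop}[{\cite[Appendix A]{F:euler}}]\label{prop:F}
After passing to a subsequence of $M_j$, there is a function $F:\mathcal E\to\mathbb Z$ with the following property.
If $x\in\mathring E$, $x_j\in M_j$ converges to $x$, and $r>0$ is small enough depending on $x$, then $\chi(\bar B(x_j,r))=F(E)$ for all large $j$.
\end{prop}

We put $F(x)=F(E)$ for $x\in\mathring E$.
A point of $X$ will be called \textit{$c$-regular} if it is $(c,\delta)$-strained for every $\delta>0$.
Every point is $0$-regular.

\begin{prop}[{\cite[10.6]{BGP}, \cite[Theorems 1.1, 1.2 and Section 3]{F:reg}}]\label{prop:reg}
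\leavevmode
\begin{enumerate}
\item $\cH^c$-almost every point of $X$ is $c$-regular.
\item In a $c$-dimensional primitive extremal subset, the $c$-regular points are dense.
\item Let $S$ be an extremal subset of dimension $\le c$ and let $\{(a_\alpha,b_\alpha)\}$ be a $(c,\delta)$-strainer at $x\in S$.
Then $(d_{a_1},\dots,d_{a_c})$ maps a neighborhood of $x$ in $S$ onto an open subset of $\mathbb R^c$, with bi-Lipschitz constants tending to $1$ as $\delta\to0$.
\end{enumerate}
\end{prop}

\section{Proof of the uniform bound}\label{sec:bound}

In this section $M$ is complete and $q$-admissible, and $0\le p\le q$.
We call a smooth function $u$ on an open subset \textit{tame} if $|\nabla u|\le1$ and $\nabla^2u\le g$.
For such $u$, put
\[A_u=2g-\nabla^2u,\qquad W_p(u)=\sum_{2a+b=p}\bar R^aA_u^b,\qquad W_{-1}(u)=0.\]
Note that $g\le A_u$ and $\pm\nabla^2u\le A_u$.
Consider a product of degree $p$ whose factors are $R$, $\bar R$, or symmetric forms between $\pm CA_u$.
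By \eqref{eq:order} it lies between $\pm CW_p(u)$.
We use this without further comment.

If $u$ is the average of tame functions $u_1,\dots,u_N$, then $u$ is tame and $A_{u_l}\le NA_u$ for every $l$.
We say that a tame function $u$ is \textit{adapted} to a frame $f$ if all $\nabla^2f_\alpha$ and $\nabla^2f_\alpha^-$ lie between $\pm6nA_u$.
The average of any tame function with all $f_\alpha/2$ and $f_\alpha^-/2$ is adapted.
Hence, in bounding $W_p(u)$ from above, we may assume that $u$ is adapted to a given frame.

To \textit{rescale by $\lambda\ge1$} means to replace $g$ by $\lambda^2g$, and to multiply tame functions, frames, and smoothings by $\lambda$.
Then $\bar R$ and $A_u$ become
\[\lambda^2\bar R+(\lambda^4-\lambda^2)g^2/2\qquad\text{and}\qquad\lambda A_u+2(\lambda^2-\lambda)g.\]
Thus admissibility, tameness, frames, and adaptedness are preserved, and the integral $\int_LW_p(u)g^c$, where $p+c=\dim L$, is multiplied by at least $\lambda^c$.

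Theorem \ref{thm:bound} follows from the case $k=0$, $u=0$ of the next proposition.

\begin{prop}\label{prop:bound}
There are $\delta_0,\dots,\delta_n>0$ depending only on $n$ with the following property.
Let $f$ be a $(k,\delta_k)$-frame and $u$ a tame function on $B(o,10r)$, where $r\le1$.
If $L$ is a level set of $f$ and $c=n-k-p\ge0$, then
\[\int_{L\cap B(o,r)}W_p(u)g^c\le Cr^c.\]
\end{prop}

We first compare $W_p$ with the Mathai-Quillen form of a level set.
The letter $L$ attached to $\nabla$, $R$, or $\Omega$ refers to the induced metric, and inequalities between forms are understood on $TL$.

\begin{lem}\label{lem:dom}
Let $u$ be adapted to a $(k,\delta)$-frame $f$.
Put $w=\Lambda(u/4+\sum_\alpha f_\alpha^-)$, where $\Lambda=\Lambda(n)$ is large.
The following hold on every level set $L$ of $f$.
\begin{enumerate}
\item $W_p(u)\le C\,\Omega^L(w)_p+CW_{p-1}(u)g$.
\item Suppose that $u'$ is tame, $A_u\le CA_{u'}$, and $h$ satisfies $|\nabla h|\le2$ and $\pm\nabla^2h\le CA_{u'}$.
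Then, at the points where $|\nabla_Lh|\ge1/2$,
\[\pm\,\Omega^L(w-th)_p\le Ce^{-t}\,W_p(u')\qquad(t\ge0).\]
The same is true with $w$ replaced by $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(G^{\alpha\beta})$ be the inverse of the Gram matrix of $\{\nabla f_\alpha\}$.
The Gauss equation reads
\begin{equation}\label{eq:gauss}
R_L=R+\frac12\sum_{\alpha,\beta}G^{\alpha\beta}\,\nabla^2f_\alpha\,\nabla^2f_\beta.
\end{equation}
If the normal component of $\nabla v$ is $-\sum\lambda_\alpha\nabla f_\alpha$, then $\nabla_L^2v=\nabla^2v+\sum\lambda_\alpha\nabla^2f_\alpha$.
These two formulas imply (2), because $|\nabla_L(w-th)|\ge t/2-C$ and the Gaussian factor absorbs all powers of $t$.

For $v=w/\Lambda$ we have $1/2\le\lambda_\alpha\le2$.
Therefore the form
\[B=g-\nabla_L^2v=g-\frac14\nabla^2u-\sum_\alpha(\nabla^2f_\alpha^-+\lambda_\alpha\nabla^2f_\alpha)\]
satisfies $A_u/4\le B\le CA_u$.
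By \eqref{eq:gauss}, $Q=R_L-\bar R$ is a sum of boundedly many products of two symmetric forms between $\pm CB$.
Hence \eqref{eq:order} gives, for $2a+b=p$,
\[\bar R^a\,(e^{\Lambda B+Q})_b\ge\left(\frac1{b!}-\frac C{\Lambda^2}\right)\Lambda^b\,\bar R^aB^b,\]
where $C$ is independent of $\Lambda\ge1$.
Fix $\Lambda$ so that the bracket is at least $1/(2\,b!)$.
Now
\[\exp(R_L-\nabla_L^2w)=e^{\bar R}\,e^{\Lambda B+Q}\,e^{-\Lambda g}.\]
In degree $p$, the terms involving a positive power of $\Lambda g$ lie between $\pm CW_{p-1}(u)g$, and the sum of the others is at least $C^{-1}W_p(u)$.
Since $|\nabla w|\le C$, we obtain (1).
\end{proof}

\begin{lem}\label{lem:slice}
Let $u$ be adapted to a $(k+1,\delta)$-frame $(f,h)$ on $U$, and let $L$ be a level set of $f$.
If $c=n-k-p\ge1$ and $0\le\phi\in C_c^\infty(U)$, then
\[\int_L\phi\,W_p(u)g^c\le C\int_L\phi\,W_p(u)\,dh^2g^{c-1}+C\int_L(\phi+|\nabla\phi|)W_{p-1}(u)g^{c+1}.\]
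\end{lem}

\begin{proof}
Apply Lemma \ref{lem:dom}(1) for the frame $f$, then Lemma \ref{lem:trans} on $L$, and then Lemma \ref{lem:dom}(2) with $u'=u$.
For any $\varepsilon>0$, the symmetric part of $(t\,dh-dw)\otimes dh$ lies between $\pm(\varepsilon g+(t+C/\varepsilon)dh^2)$.
We obtain the asserted inequality with the extra term $C'\varepsilon\int_L\phi W_p(u)g^c$ on the right, where $C'$ is independent of $\varepsilon$.
Take $\varepsilon=1/(2C')$ and move this term to the left.
\end{proof}

Let $0<s<r\le1/10$.
We say that $\An(x;s,r)$ is \textit{$\varepsilon$-straight} if for every $z\in\An(x;s/2,2r)$ there is a point $z'$ such that
\begin{equation}\label{eq:straight}
|xz'|=2|xz|,\qquad|zz'|\le(1+\varepsilon)|xz|.
\end{equation}
The following lemma is proved in Appendix \ref{sec:A}.

\begin{lem}\label{lem:ann}
Let $\nu$ be a finite Borel measure without atoms, supported in $\bar B(o,1)$.
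If every $\varepsilon$-straight annulus centered in $\supp\nu$ has measure $\le1$, then $\nu(M)\le C(n,\varepsilon)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:bound}]
We use induction on $p$ and, for fixed $p$, induction on $c$.
The numbers $\delta_k$ are chosen in decreasing order of $k$, independently of $p$.
By rescaling, we may assume that the ball in the statement has radius $1$.
If $k=n$, then $L\cap B(o,1)$ has at most one point, since otherwise \eqref{eq:lin} gives a unit vector almost orthogonal to all $\nabla f_\alpha$.

Let $k<n$ and assume that $u$ is adapted to $f$.
Let $\nu$ be the measure $W_p(u)g^c$ on $L\cap B(o,1)$.
By Lemma \ref{lem:ann}, it suffices to show that $\nu(\An(x;s,r))\le C$ for every $\varepsilon$-straight annulus with $x\in L\cap\bar B(o,1)$, where $\varepsilon$ is a small constant.

\step{Step 1}
Let $z\in L\cap\An(x;s/2,2r)$, put $\ell=|xz|$, and take $z'$ as in \eqref{eq:straight}.
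Let $h$ and $h^-$ be smoothings of $d_x$ and $d_{z'}$.
For $y\in B(z,10\varepsilon\ell)$ we have
\[|xy|+|yz'|-|xz'|\le21\varepsilon\ell.\]
By Toponogov's theorem, any shortest paths from $y$ to $x$ and $z'$ make an angle $\ge\pi-C\sqrt\varepsilon$.
Since $f(z)=f(x)$, we also have $|f(y)-f(x)|\le C\varepsilon\ell$, and \eqref{eq:lin} gives $|\langle\nabla f_\alpha,\nabla h\rangle|\le C(\delta_k+\varepsilon)$ at $y$.
The Hessians of $h$ and $h^-$ at $y$ are at most $(C/\ell)g$.
Consequently, after rescaling by $(\varepsilon\ell)^{-1}$, the map $(f,h)$ is a $(k+1,C(\delta_k+\sqrt\varepsilon))$-frame on $B(z,10)$.
Choose $\delta_k$ and $\varepsilon$ so that $C(\delta_k+\sqrt\varepsilon)\le\delta_{k+1}$.
In particular, $|\nabla_Lh|\ge1/2$ at $z$.

\step{Step 2}
Suppose $c\ge1$.
In the rescaled ball of Step 1, replace $u$ by a function adapted to $(f,h)$.
Apply Lemma \ref{lem:slice} with a cutoff supported in $B(z,1)$ and equal to $1$ on $B(z,1/2)$.
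The first integral on the right is bounded by the coarea formula on $L$ and the case $(p,c-1)$ for the frame $(f,h)$.
The second is bounded by the case $(p-1,c+1)$.
In the original scale this gives
\[\nu(B(z,\varepsilon\ell/2))\le C\ell^c.\]
Each dyadic piece of $L\cap\An(x;s,r)$ is covered by at most $C$ such balls.
Summing a geometric series, we get $\nu(\An(x;s,r))\le C$.

\step{Step 3}
Suppose $c=0$, so that $p=\dim L\ge1$.
Let $h$ be a smoothing of $d_x$ on $\An(x;s/4,4r)$.
Take a cutoff $0\le\phi\le1$ supported in $\An(x;s/2,2r)$ and equal to $1$ on $\An(x;s,r)$, with $|\nabla\phi|\le C/d_x$.
By Step 1, $h|_L$ has no critical points on $\supp\phi$.
Lemmas \ref{lem:dom}(1) and \ref{lem:trans} yield
\[\int_L\phi\,W_p(u)\le C\int_0^\infty\!\!\int_L\Omega^L(w-th)_{p-1}(d\phi\otimes dh)\,dt+C\int_L\phi\,W_{p-1}(u)g.\]
The last integral is bounded by the case $(p-1,1)$.
The double integral is invariant under rescaling, and only the shells $\An(x;s/2,s)$ and $\An(x;r,2r)$ contribute to it.
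Rescale either shell to $\An(x;1,2)$.
Then $u'=(u+h/10)/2$ is an average of tame functions on $\An(x;1/2,4)$.
By Lemma \ref{lem:dom}(2), the shell contributes at most
\[C\int_{L\cap\An(x;1,2)}W_{p-1}(u')g.\]
This is bounded by the case $(p-1,1)$, applied to boundedly many balls of radius $1/100$.
The induction is complete.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $M_j$, $X$, and $i$ be as in Theorem \ref{thm:main}.
Let $S$ be the union of the primitive extremal subsets of dimension $\le i$.
It is an extremal subset, and $F=0$ on $X\setminus S$.
We write $o(1)$ for quantities tending to zero as $j\to\infty$ with all other parameters fixed.
For $c\ge i$, consider the following statement, which we regard as true for $c>n$.
\begin{itemize}
\item[$(\mathrm Z_c)$] If $0<r\le1$ and $u_j$ is tame on a ball $B(o_j,10r)\subset M_j$, then
\[\int_{B(o_j,r)}W_{n-c}(u_j)g^c\to0.\]
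\end{itemize}
This statement is preserved under rescaling by a fixed $\lambda\ge1$.
Indeed, if $u$ is tame for $\lambda^2g$, then $\lambda^{-2}u$ is tame for $g$, and the corresponding forms $W_{n-c}$ are comparable up to constants depending on $\lambda$.

We first realize $F(x)$ as the Euler characteristic of a piece of a level set.
Let $x\in X$ be $c$-regular, let $x_j\to x$, and let $\delta>0$ be small.
Choose a $(c,\delta')$-strainer $\{(a_\alpha,b_\alpha)\}$ at $x$ with $\delta'\ll\delta$, and lift it to $M_j$.
Let $f_\alpha$ and $f_\alpha^-$ be smoothings of the distance functions from the lifts of $a_\alpha$ and $b_\alpha$, shifted so that $f(x_j)=0$.
Let $h$ be a smoothing of $d_{x_j}$.

\begin{lem}\label{lem:fiber}
For every sufficiently small $r>0$, the following hold for large $j$ after rescaling by $1/r$.
The map $f$ is a $(c,\delta)$-frame on $B(x_j,100)$.
If $|y|\le1/2$, then $|\nabla_{L_y}h|\ge1/2$ on $L_y\cap\{1\le h\le3\}$, and
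\[\chi(L_y\cap\{h\le1\})=F(x).\]
\end{lem}

\begin{proof}
The first assertion follows from the strainer inequalities and Toponogov's theorem, since the upper Hessian bounds are multiplied by $r$.
For small $r$, the rescaled space $X$ is close to its tangent cone at $x$.
Hence each $z\in\An(x_j;1/2,4)$ has a point $z'$ with comparison angle $\tilde\angle x_jzz'>\pi-\delta$.
Together with \eqref{eq:lin}, this shows that on this annulus
\[|\nabla h|=1+O(\delta),\qquad\langle\nabla f_\alpha,\nabla h\rangle=f_\alpha/h+O(\delta).\]
The bound for $|\nabla_{L_y}h|$ follows.

Put $K=\{h\le1\}$.
On the annulus, the flow of $-\nabla h$ decreases both $h$ and $d_{x_j}$ at a definite rate.
So $K$ is homotopy equivalent to $\bar B(x_j,1)$, and $\chi(K)=F(x)$ by Proposition \ref{prop:F}.
Where $|f|\ge1/2$, the vector field $Y=-\sum f_\alpha\nabla f_\alpha$ decreases $|f|$ at a definite rate, and on $\partial K$ it satisfies $Yh=-|f|^2+O(\delta)<0$.
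Thus $K$ deformation retracts to $K\cap\{|f|\le1/2\}$.
Over the disk $\{|y|\le1/2\}$, both $f|_K$ and $f|_{\partial K}$ are proper submersions.
By Ehresmann's theorem, $K\cap\{|f|\le1/2\}$ is the product of this disk and $L_y\cap K$.
\end{proof}

Fix a smooth function $\zeta\ge0$ on $\mathbb R^c$, supported in $\{|y|<1/2\}$, with $\zeta(0)>0$ and $\int\zeta=1$.
Fix a smooth $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$.
In the situation of Lemma \ref{lem:fiber}, put
\[\phi=\zeta(f)\,\psi(h).\]

\begin{lem}\label{lem:gb}
Let $i\le c\le n$ and assume $(\mathrm Z_{c+1})$.
In the situation of Lemma \ref{lem:fiber}, let $u=u_j$ be adapted to $f$, and let $w$ be either the function of Lemma \ref{lem:dom} or $0$.
Then
\[\int_{\mathbb R^c}\int_{L_y}\phi\,\Omega^{L_y}(w)\;dy=(2\pi)^{(n-c)/2}F(x)+o(1).\]
\end{lem}

\begin{proof}
For each $y\in\supp\zeta$, perturb $h|_{L_y}$ inside $\{h<1\}$ to a Morse function, and apply the last part of Lemma \ref{lem:trans} on $L_y$.
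By Lemma \ref{lem:fiber}, the critical points contribute $(2\pi)^{(n-c)/2}\zeta(y)F(x)$.
The remaining integrand is supported in $\{2\le h\le3\}$, where $h$ has not been changed.
Put $u'=(u+h/10)/2$.
By Lemma \ref{lem:dom}(2) and \eqref{eq:coarea}, the total error is at most
\[C\int_{\{2\le h\le3\}}W_{n-c-1}(u')g^{c+1},\]
which tends to zero by $(\mathrm Z_{c+1})$.
\end{proof}

\begin{prop}\label{prop:support}
Let $i\le c\le n$, and let $u_j$ be tame on $B(o_j,10r_0)$, where $o_j\to o\in X$ and $r_0\le1$.
Then every subsequential weak limit $\mu$ of $W_{n-c}(u_j)g^c$ on $B(o,2r_0)$ satisfies
\[\mu\le C\,\cH^c|_S.\]
In particular, $(\mathrm Z_c)$ holds for all $c>i$.
\end{prop}

\begin{proof}
Subsequential limits exist by Proposition \ref{prop:bound}.
For $c>i$ we have $\cH^c(S)=0$, so the inequality implies $(\mathrm Z_c)$.
By downward induction on $c$, we may therefore assume $(\mathrm Z_{c+1})$.

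Proposition \ref{prop:bound} gives $\mu(B(x,r))\le Cr^c$ for small $r$, and hence $\mu\le C\cH^c$.
By Proposition \ref{prop:reg}(1), it remains to show that $\mu$ vanishes near each $c$-regular point $x\notin S$.
Rescale around $x$ as in Lemma \ref{lem:fiber}, and assume that $u=u_j$ is adapted to $f$.
Put $p=n-c$.
For $0\le k<c$, apply Lemma \ref{lem:slice} to the frame $(f_1,\dots,f_{k+1})$ and integrate over the values of $(f_1,\dots,f_k)$.
By \eqref{eq:coarea} and $(\mathrm Z_{c+1})$,
\[\int_{M_j}\phi\,W_p(u)\,df_1^2\cdots df_k^2\,g^{c-k}\le C\int_{M_j}\phi\,W_p(u)\,df_1^2\cdots df_{k+1}^2\,g^{c-k-1}+o(1).\]
Combining these inequalities and using Lemma \ref{lem:dom}(1), we obtain
\begin{align*}
\int_{M_j}\phi\,W_p(u)g^c&\le C\int_{\mathbb R^c}\int_{L_y}\phi\,W_p(u)\;dy+o(1)\\
&\le C\int_{\mathbb R^c}\int_{L_y}\phi\,\Omega^{L_y}(w)\;dy+o(1).
\end{align*}
Since $F(x)=0$, this tends to zero by Lemma \ref{lem:gb}.
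The function $\phi$ is bounded away from zero on a ball around $x_j$, uniformly in $j$.
Hence $\mu$ vanishes near $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:support}, $(\mathrm Z_{i+1})$ holds.
Let $x$ be an $i$-regular point and rescale as in Lemma \ref{lem:fiber} with $c=i$.
Lemma \ref{lem:gb} for $w=0$ gives
\begin{equation}\label{eq:fiber}
\int_{\mathbb R^i}\int_{L_y}\phi\,e^{R_{L_y}}\,dy=(2\pi)^{(n-i)/2}F(x)+o(1).
\end{equation}
If $n-i$ is odd, the left hand side is zero.
Then $F$ vanishes on all $i$-dimensional strata by Proposition \ref{prop:reg}(2), and the theorem follows.

Now let $n-i=2m$.
We claim that
\begin{equation}\label{eq:claim}
\int_{M_j}\phi\,e^Rg_i=(2\pi)^mF(x)+O(\delta)+o(1).
\end{equation}
For $i=0$ this is \eqref{eq:fiber}, so we assume $i\ge1$ in the first two steps.

\step{Step 1}
We show that the Hessians of the frame contribute little (compare the convex lens estimate in \cite[Section 4]{LP}).
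By the definition of a frame, the function
\[v=\frac1{2i\delta}\sum_{\alpha}(f_\alpha+f_\alpha^-)\]
is tame.
Since each of the $2i$ functions in the sum has Hessian $\le\delta g$, we have $\pm\nabla^2f_\alpha\le2i\delta A_v$.
By Proposition \ref{prop:bound}, the integral of $W_{2m}(v)g^i$ over $B(x_j,4)$ is at most $C$.
Therefore, if a product $P$ of degree $2m$ of curvature tensors and Hessians $\nabla^2f_\alpha$ contains at least one Hessian, then
\begin{equation}\label{eq:small}
\int_{B(x_j,4)}|PH_1\cdots H_i|\le C\delta
\end{equation}
for any symmetric forms $H_1,\dots,H_i$ between $\pm Cg$.

\step{Step 2}
Apply Lemma \ref{lem:trans} on $M_j$ with $w=0$ and $f_\alpha$ in place of $h$.
The term with $d\phi$ is $o(1)$ by $(\mathrm Z_{i+1})$.
In the other term, we drop the Hessians by \eqref{eq:small} and integrate in $t$.
This gives
\[\int_{M_j}\phi\,R^m\Bigl(g_i-\frac{df_\alpha^2}{|\nabla f_\alpha|^2}\,g_{i-1}\Bigr)=O(\delta)+o(1).\]
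Let $e^1,\dots,e^i$ be the Gram-Schmidt orthonormalization of $df_1,\dots,df_i$.
We may replace $df_\alpha/|\nabla f_\alpha|$ by $e^\alpha$ with error $O(\delta)$, by Proposition \ref{prop:bound}.
We may also interchange $R$ and $\bar R$ with error $o(1)$, by $(\mathrm Z_{i+1})$.
Completing $\{e^\alpha\}$ to an orthonormal coframe and expanding $g_i$, we see that
\[0\le\bar R^m\bigl(g_i-(e^1)^2\cdots(e^i)^2\bigr)\le\sum_{\alpha=1}^i\bar R^m\bigl(g_i-(e^\alpha)^2g_{i-1}\bigr).\]
Hence
\[\int_{M_j}\phi\,e^Rg_i=\int_{M_j}\phi\,e^R(e^1)^2\cdots(e^i)^2+O(\delta)+o(1).\]
By \eqref{eq:coarea}, \eqref{eq:gauss}, and \eqref{eq:small}, the integral on the right differs from the left hand side of \eqref{eq:fiber} by $O(\delta)$.
This proves \eqref{eq:claim}.

\step{Step 3}
We return to the original scale.
By Proposition \ref{prop:support} with $u_j=0$, any subsequential limit of $V_i(M_j,\cdot)$ has the form $\vartheta\,\cH^i|_S$ with $\vartheta$ bounded.
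By Proposition \ref{prop:reg}, almost every $x\in S$ is $i$-regular and is a Lebesgue point of $\vartheta$.
For such $x$, let $\bar f=(d_{a_\alpha}-d_{a_\alpha}(x))_\alpha$ be the strainer map chosen above.
Letting $j\to\infty$ in \eqref{eq:claim}, we get
\[\left|r^{-i}\int_S\zeta(\bar f/r)\,\psi(d_x/r)\,\vartheta\,d\cH^i-F(x)\right|\le C\delta\]
for all small $r$.
By Proposition \ref{prop:reg}(3), $\bar f$ is an almost isometric chart of $S$ near $x$.
Letting $r\to0$ and then $\delta\to0$, we conclude that $\vartheta(x)=F(x)$.
Thus every subsequential limit equals $F\,\cH^i|_S$, as required.
\end{proof}

\section{Proof for smooth limits}\label{sec:smooth}

Let $(X,g_X)$ be a closed Riemannian $k$-manifold as in Theorem \ref{thm:smooth}.
The case $i\ge k$ is contained in Theorem \ref{thm:main}, so we assume $i<k$.
The results of Section \ref{sec:main} apply with $k$ in place of $i$.
In this section constants may depend on the data fixed on $X$.

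By a partition of unity, it suffices to work in a small convex ball $U\subset X$ with smooth distance coordinates $y^\alpha=d_{p_\alpha}$, where the points $p_\alpha\notin\bar U$ are close to $U$.
Let $f_\alpha$ be a smoothing of the distance function from a lift of $p_\alpha$ to $M_j$.
These functions are the coordinates of a map $f$ to $U$.
For large $j$ it is defined over any given compact subset of $U$, and it is $o(1)$-close to the Gromov-Hausdorff approximation.
A hat denotes the pullback by $f$.

Short geodesics in $X$ are extendable.
Toponogov's theorem, applied to an angle and to its supplement, therefore shows that the angles between the lifted shortest paths converge.
Hence, locally uniformly,
\begin{equation}\label{eq:gram}
\langle\nabla\hat\varphi,\nabla\hat\psi\rangle-\langle\nabla\varphi,\nabla\psi\rangle\circ f\to0\qquad(\varphi,\psi\in C^\infty(U)).
\end{equation}
For the same reason, if $h_z$ is a smoothing of the distance function from a lift of $z\in U$, then $|\nabla h_z-\nabla\hat d_z|\to0$ locally uniformly over $U\setminus\{z\}$.
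Put $N_\alpha=\nabla^2f_\alpha-f^*\nabla^2y^\alpha$.
The chain rule gives
\begin{equation}\label{eq:chain}
\nabla^2\hat\varphi=f^*\nabla^2\varphi+\sum_\alpha\widehat{\partial_\alpha\varphi}\,N_\alpha.
\end{equation}
Locally, all these forms lie between $\pm CA_u$, where the tame function $u$ is a small multiple of $\sum f_\alpha$.
Thus Proposition \ref{prop:bound} bounds all the integrals below in which the curvatures and Hessians have total degree $\le n-i$.

A \textit{test form} of degree $s$ is a finite sum of forms $\psi\Pi$, where $\psi\in C_c^\infty(U)$ and $\Pi=dv_1^2\cdots dv_s^2$ with $v_r\in C^\infty(U)$.
The product of a test form and a smooth symmetric form of degree $1$ is again a test form.
Set
\[\Delta_j(\omega,l)=\int_{M_j}\hat\omega\,g^le^R-(2\pi)^{(n-k)/2}F(X)\int_X\omega\,g_X^l\,e^{R_X}.\]
We prove the following statement for $c\ge i$ by downward induction.
\begin{itemize}
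\item[$(\mathrm S_c)$] $\Delta_j(\omega,l)\to0$ for every test form $\omega$ of degree $s$ and every $l\ge0$ with $s+l=c$.
\end{itemize}
Theorem \ref{thm:smooth} follows from the case $s=0$, $l=i$ and Theorem \ref{thm:bound}.

For $c>k$, the statement follows from $(\mathrm Z_c)$.
If $n-c$ is odd, both terms of $\Delta_j$ vanish.
Indeed, either $k-c$ is odd, or $n-k$ is odd and $F(X)=0$ by Theorem \ref{thm:main}.
From now on let $i\le c\le k$ and $n-c=2m$, and assume $(\mathrm S_{c'})$ for all $c'>c$.

\begin{lem}\label{lem:hess}
If $a\le m-1$, then for all test forms $\omega$ and all $l,\alpha,\beta$,
\[\int_{M_j}N_\alpha R^a\hat\omega\,g^l\to0,\qquad\int_{M_j}N_\alpha\nabla^2f_\beta\,R^a\hat\omega\,g^l\to0.\]
\end{lem}

\begin{proof}
Choose a constant $\lambda$ such that $\nabla^2f_\beta\le\lambda g$.
Consider the nonnegative forms of degree $n-1$ of the two kinds
\[T=\bar R^a\,\hat\Pi g^l,\qquad T=(\lambda g-\nabla^2f_\beta)\bar R^a\,\hat\Pi g^l\qquad(a\le m-1).\]
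By the binomial formula, it is enough to show that $TN_\alpha\wto0$ on $U$.
We do this first for all forms of the first kind, and then for those of the second kind.
Passing to a subsequence, assume that $TN_\alpha\wto\nu_\alpha$ and $Tg\wto\mu$.

We have
\begin{equation}\label{eq:vert}
T(g-\hat g_X)\wto0.
\end{equation}
For the first kind, this follows from $(\mathrm S_{c'})$ with $c'\ge c+2$.
For the second kind, the first assertion of the lemma allows us to replace $\nabla^2f_\beta$ by $f^*\nabla^2y^\beta$, after which the same reason applies.

Fix $z\in U$ and put $\rho=\cosh d_z$ and $v=\cosh h_z-\hat\rho$.
Then $|\nabla v|\to0$ locally uniformly over $U\setminus\{z\}$.
We claim that
\begin{equation}\label{eq:exact}
\int_{M_j}\hat\psi\,T\,\nabla^2v\to0\qquad(\psi\in C_c^\infty(U\setminus\{z\})).
\end{equation}
To see this, expand $T$ in powers of $R$, and apply \eqref{eq:boch} with $u=f_\beta$ and $\sigma=\hat\psi(1\otimes dv)\hat\Pi g^{l'}$.
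By \eqref{eq:sigma}, every term other than the one with $\nabla^2v$ has $dv$ as a factor, and its curvatures and Hessians have total degree $\le2a+2\le2m$.
These terms tend to zero, which proves \eqref{eq:exact}.

On $U$ we have $\nabla^2\rho\ge(1-Cd_z^2)g_X$, with $C$ independent of $z$.
By \eqref{eq:chain} and the Hessian bound for smoothings,
\[\sum_\alpha\widehat{\partial_\alpha\rho}\,N_\alpha+\nabla^2v=\nabla^2\cosh h_z-f^*\nabla^2\rho\le g-\hat g_X+(C\hat d_z^{\,2}+o(1))g.\]
Multiply this by $T\ge0$ and pass to the limit using \eqref{eq:vert} and \eqref{eq:exact}.
We obtain
\[\sum_\alpha(\partial_\alpha\cosh d_z)\,\nu_\alpha\le Cd_z^2\,\mu\qquad\text{on }U\setminus\{z\}.\]
Let $\xi^\alpha$ be the density of $\nu_\alpha$ with respect to $\mu+\sum|\nu_\alpha|$, and put $\xi=\sum\xi^\alpha\partial_\alpha$.
For almost every $x$, the inequality
\[\langle\nabla\cosh d_z,\xi\rangle(x)\le C|xz|^2\]
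holds for a countable dense set of $z$, and hence for all $z\in U$.
Taking $z=\exp_x(-t\xi(x))$, dividing by $t$, and letting $t\downarrow0$, we get $\xi(x)=0$.
Thus $\nu_\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
It remains to verify $(\mathrm S_c)$.
Let $\omega=\psi\Pi$ have degree $s$ and let $l=c-s$.
Write $g_X=\sum\gamma_{\alpha\beta}\,dy^\alpha\otimes dy^\beta$ and put
\[\sigma_\alpha=\sum_\beta\hat\psi\,\hat\gamma_{\alpha\beta}\,(1\otimes df_\beta)\,\hat\Pi g^l.\]
Apply the second identity of \eqref{eq:boch} to $\sigma_\alpha$ and $u=f_\alpha$, and sum over $\alpha$.
By \eqref{eq:sigma} and \eqref{eq:gram},
\[\int_{M_j}\bigl((k-s)\,\hat\omega\,g^l-l\,\hat\omega\,\hat g_X\,g^{l-1}\bigr)e^R=\sum_\alpha\int_{M_j}D\sigma_\alpha\,\nabla^2f_\alpha\,e^R+o(1).\]
The right hand integrals vanish if $m=0$.
Otherwise, each of their terms contains $R^{m-1}$, at most two Hessians, and at most one nonsymmetric factor, which we symmetrize.
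By \eqref{eq:chain} and Lemma \ref{lem:hess}, the Hessians can be replaced one after the other by the pullbacks of the corresponding Hessians on $X$.
In either case the right hand side becomes $\int_{M_j}\hat\omega'g^le^R+o(1)$ for a test form $\omega'$ of degree $s+2$.

The same computation on $X$ itself gives an exact identity with the same $\omega'$.
Subtracting a multiple of it and using $(\mathrm S_{c+2})$, we obtain
\begin{equation}\label{eq:rec}
(k-s)\,\Delta_j(\omega,l)-l\,\Delta_j(\omega g_X,l-1)\to0,
\end{equation}
where the second term is absent for $l=0$.

If $c<k$, then $k-s>0$, and $(\mathrm S_c)$ follows from \eqref{eq:rec} by induction on $l$.
If $c=k$, then $k-s=l$, and \eqref{eq:rec} gives $\Delta_j(\omega,l)=\Delta_j(\omega g_X^l,0)+o(1)$.
Write $\omega g_X^l=\varphi g_X^k$ with $\varphi\in C_c^\infty(U)$.
Applying the same relation to $\varphi$, we get $\Delta_j(\omega,l)=\Delta_j(\varphi,k)+o(1)$.
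This tends to zero by Theorem \ref{thm:main} for $V_k$.
\end{proof}

\appendix

\section{}\label{sec:A}

Here we prove Lemma \ref{lem:ann}.
The idea is that a measure of large mass has a point around which many disjoint annuli are heavy.
On the other hand, as in Gromov's critical point argument \cite{G}, straightness around a given point can fail only at boundedly many scales.

\begin{proof}[Proof of Lemma \ref{lem:ann}]
Put $K=\supp\nu$.
By the Bishop-Gromov inequality there is $\Theta=\Theta(n)\ge1$ such that any subset of a ball of radius $r\le2$ is covered by $\Theta$ balls of radius $r/200$ centered in that subset.

Suppose that $x\in K$, $r\le1/100$, and $\nu(B(x,r))\ge T>0$.
If $\nu(B(x,5r))>\Theta T$, there is a ball of radius $r/2$, centered in $K\cap B(x,5r)$, with measure $\ge T$.
We replace $B(x,r)$ by this ball and repeat.
The process stops because $K$ is compact and $\nu$ has no atoms.
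We thus obtain $x'\in K$ and $r'\le r$ such that
\begin{equation}\label{eq:pick}
|xx'|\le10r,\qquad\nu(B(x',r'))\ge T,\qquad\nu(B(x',5r'))\le\Theta T.
\end{equation}

Let $N\ge2$, put $T_l=4(2\Theta)^{N-l}$, and assume $\nu(M)\ge T_0$.
It suffices to bound $N$.
Start with $x_0=o$ and $r_0=2$.
If $\nu(B(x_l,r_l))\ge T_l$, then some ball of radius $r_l/200$ centered in $K\cap B(x_l,r_l)$ has measure $\ge T_{l+1}$.
Applying \eqref{eq:pick} to it, we find $x_{l+1}\in K$ and $r_{l+1}\le r_l/200$ such that $|x_lx_{l+1}|\le\frac{21}{20}r_l$ and
\[\nu(B(x_{l+1},r_{l+1}))\ge T_{l+1},\qquad\nu(B(x_{l+1},5r_{l+1}))\le T_l/2.\]
The point $x=x_N$ satisfies $|xx_l|\le2r_l$ for all $l$.
Therefore
\[\nu(\An(x;3r_{l+1},3r_l))\ge T_l/2>1\qquad(1\le l<N).\]
By assumption, none of these annuli is $\varepsilon$-straight.
Hence there are points $z_l$ with $r_{l+1}\le|xz_l|\le6r_l$ for which no point $z'$ satisfies \eqref{eq:straight}.

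Fix a shortest path from $x$ to each $z_l$.
Let $l'\ge l+2$ and put $t=|xz_{l'}|$, so that $2t\le|xz_l|$.
Suppose the paths to $z_l$ and $z_{l'}$ make an angle $\le\varepsilon/2$.
By Toponogov's theorem, $z_{l'}$ lies within $(\varepsilon/2)\sinh t\le\varepsilon t$ of the point at distance $t$ from $x$ on the path to $z_l$.
Then the point at distance $2t$ on that path satisfies \eqref{eq:straight} for $z=z_{l'}$, a contradiction.
Thus the directions to $z_1,z_3,z_5,\dots$ are $\varepsilon/2$-separated in the unit sphere of $T_xM$, and $N\le C(n,\varepsilon)$.
\end{proof}

\end{document}
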